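\documentclass[letterpaper,11pt]{article}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\cF}{\mathcal{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{plain}
\newtheorem{claim}{Claim}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\title{Near-Tight Small-Space Bounds for Element Distinctness,\\ $k$-SUM and Linear Degeneracy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given $n$ numbers, \emph{element distinctness} asks whether two are equal, and \emph{$k$-SUM} asks whether $k$ of them add up to zero. Many algorithms for these problems inspect the input through \emph{linear tests}: they ask for the sign of a sum of a few input numbers with small coefficients. With unlimited memory such tests are very powerful. Kane, Lovett and Moran [STOC'18] showed that $O(n\log^2 n)$ of them solve $k$-SUM for every fixed $k$. Yao [FOCS'88] showed that element distinctness needs nearly quadratic time when memory is small, but his theorem covers only plain comparisons. This leaves a basic question:
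\begin{quote}
\emph{Can linear tests beat brute force when memory is small?}
\end{quote}
We show that they cannot. Let $\cF$ be any family of pairwise non-proportional linear forms with a bounded number of terms and bounded integer coefficients. Consider a randomized branching program with space $S$ whose tests have at most $r$ terms and integer coefficients of absolute value at most $\Gamma$. If it decides whether some form in $\cF$ vanishes, then it needs time
\[
T=\Omega\big(|\cF|/(\Gamma S)^{C}\big),
\]
where $C$ depends only on $r$. So in polylogarithmic space, and for every constant $r$ and $\Gamma$, the complexity of $k$-SUM is $\widetilde\Theta(n^k)$ and that of element distinctness is $\widetilde\Theta(n^2)$. The bound holds for each family separately, which makes brute force universally optimal up to polylogarithmic factors. We also obtain near-tight small-space bounds for finding one of $m$ duplicates, and for detecting affine degeneracy with orientation tests.
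\end{abstract}

\section{Introduction}

For a list $x$ of $n$ numbers, \emph{element distinctness} asks whether $x_i-x_j=0$ for some $i\ne j$, and \emph{$k$-SUM} asks whether some $k$ entries have sum zero. Both are cases of \emph{linear degeneracy}: a family $\cF$ of short linear forms is fixed, and we must decide whether one of them vanishes on $x$. Brute force evaluates the forms one by one. It takes $|\cF|$ steps and uses $O(\log n)$ bits of memory.

\paragraph{Complexity.}
Lower bounds for these problems usually restrict how an algorithm may look at its input. An \emph{$r$-linear test} asks for the sign of a linear function of at most $r$ entries. A comparison is a $2$-linear test. Element distinctness takes $\Theta(n\log n)$ comparisons, and van der Hoog, Rotenberg and Rutschmann~\cite[arXiv'25]{HRR} refined this to bounds that depend on the duplicates in the input.

For $k$-SUM, Erickson~\cite[SODA'95]{Erickson} proved that $\Omega(n^{\lceil k/2\rceil})$ $k$-linear tests are needed. Ailon and Chazelle~\cite[JACM'05]{AC} gave weaker bounds for slightly longer tests. Longer tests turned out to help a great deal. Gr{\o}nlund and Pettie~\cite[FOCS'14]{GP} solve 3SUM with $\widetilde O(n^{3/2})$ $4$-linear tests. Kane, Lovett and Moran~\cite[STOC'18]{KLM} solve $k$-SUM with $O(n\log^2 n)$ tests that are $2k$-linear and have coefficients in $\{-1,0,1\}$. Counting tests alone therefore cannot explain why $k$-SUM appears to be hard.

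\paragraph{Time and space.}
A decision tree remembers every answer. A \emph{branching program} with space $S$ has only $2^S$ states. Borodin, Fischer, Kirkpatrick, Lynch and Tompa~\cite[JCSS'81]{BFKLT} proved that comparison-based sorting in time $T$ needs $TS=\Omega(n^2)$, and conjectured the same for element distinctness. Yao~\cite[TCS'82]{Yao82} studied sorting with linear tests. Arguments for sorting measure progress by the output, which a decision problem does not offer.

For element distinctness with comparisons, Borodin, Fich, Meyer auf der Heide, Upfal and Wigderson~\cite[SICOMP'87]{BFMUW} proved $TS=\Omega(n^{3/2}\sqrt{\log n})$. Yao~\cite[FOCS'88]{Yao88} improved this to $TS\ge n^{2-O(1/\sqrt{\log n})}$. Recently, Magniez and Zur~\cite[arXiv'26]{MZ} proved tight tradeoffs under a different restriction, namely symmetry under renaming the values. We know of no extension of Yao's theorem to longer tests, and of no superquadratic tradeoff for 3SUM.

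\paragraph{Faster algorithms with more space or stronger operations.}
Lincoln, Vassilevska Williams, Wang and Williams~\cite[ICALP'16]{LVWW} solve 3SUM in $O(n^2)$ time with $O(\sqrt n)$ words. If values may be hashed, then even logarithmic space suffices to beat brute force. Beame, Clifford and Machmouchi~\cite[FOCS'13]{BCM} solve element distinctness in $\widetilde O(n^{3/2})$ time using a random oracle. Chen, Jin, Williams and Wu~\cite[SODA'22]{CJWW} removed the oracle, with polylogarithmic space. For programs that can read values, the known lower bounds are only slightly superlinear~\cite[JACM'03]{BSSV}.

\paragraph{Problem statement.}
Linear tests lie between comparisons and reading values, and it is not obvious which of the two they resemble. A program can store a few entries and use their sums as a ruler to measure the others. It can also combine near-solutions to get new ones. If $a+b+c$ and $a+b'+c'$ are both close to zero, then so is $b+c-b'-c'$. One might hope to iterate such steps, reading values ever more precisely until hashing becomes possible. We ask: \emph{can linear tests beat brute force when memory is small?}

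\paragraph{Universal optimality.}
We want an answer for every family $\cF$. In the framework of \emph{universal optimality}~\cite{HWZ,HHRTT,HRR}, one fixes the combinatorial structure of an instance and takes the worst case over the values. An algorithm then competes with all algorithms that are tailored to this structure. Here the structure is $\cF$. It could be the set of triangles of a graph, with one variable for each edge weight. A lower bound must then hold against programs designed for that graph.

\paragraph{Contributions.}
We answer the question negatively. Consider randomized programs whose tests are $r$-linear and have integer coefficients of absolute value at most $\Gamma$. We prove that linear degeneracy needs time
\[
T=\Omega\big(|\cF|/(\Gamma S)^C\big)
\]
for \emph{every} family $\cF$, where $C$ depends only on $r$ (Theorem~\ref{thm:main}). In polylogarithmic space, $k$-SUM thus needs $\widetilde\Omega(n^k)$ of the very tests of which $O(n\log^2 n)$ suffice with unlimited space. For $r=k$, the bound of Erickson rises from $n^{\lceil k/2\rceil}$ to $\widetilde\Omega(n^k)$, for small space and small coefficients. For $k=2$, we extend Yao's near-quadratic bound to tests of any constant length.

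We give two further applications. Finding a duplicate in a list with $m$ duplicate pairs takes $\widetilde\Theta(n^2/m)$ time in polylogarithmic space (Theorem~\ref{thm:dup}). Detecting $d+1$ points on a common hyperplane in $\mathbb R^d$ takes $\widetilde\Theta(n^{d+1})$ orientation tests in polylogarithmic space (Theorem~\ref{thm:affine}).

Our exponent $C$ is exponential in $r$, and we do not determine the best one. In particular, we do not settle the conjecture $TS=\Omega(n^2)$ for comparisons. Section~\ref{sec:degeneracy} shows that $C$ must grow with $r$, and that some restriction on $\Gamma$ is necessary.

\paragraph{Techniques.}
All results follow from Theorem~\ref{thm:tight}: on a random input, a small-space program needs about $1/\eps$ steps to execute a test whose value is within $\eps$ of zero. Measuring progress by near-equalities goes back to~\cite{BFMUW}. The union bound over the states at the start of a time window is the method of~\cite{BFKLT,BC}. From Yao~\cite{Yao88} we take the induction over growing windows, in which the gain from a longer window is cancelled by demanding more precision.

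The new difficulty is that near-equalities imply one another. We therefore count all near-equalities among the variables that a window has measured precisely, whether or not it tests them. This count is not additive, since a near-equality may use variables from both halves of a window. We control such cases by replaying one half first, and by a second induction on the number of variables that are held fixed. To avoid losing a constant factor at each scale, we follow the program on a noisy copy of the input. The property of Laplace noise that we use is familiar from differential privacy~\cite{DMNS}.

\section{Preliminaries}

Throughout, $r$ and $k$ are constants, $n$ is sufficiently large, and $\log$ has base two. Constants in $\Omega(\cdot)$ may depend on $r$ and $k$.

\paragraph{Tests and programs.}
A \emph{test} is a function $\tau(x)=q_0+\sum_{i=1}^n q_ix_i$ with integer coefficients of absolute value at most $\Gamma$. Its \emph{support} $\supp\tau=\{i\ge1: q_i\ne0\}$ must have between $1$ and $r$ elements, which we call the variables of $\tau$. The test is \emph{homogeneous} if $q_0=0$.

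An \emph{$(r,\Gamma)$-program} is a directed acyclic graph with one source. Each inner node holds a test and has three outgoing edges, one for each sign of the test. Each sink holds an output. The program has \emph{space} $S$ if it has at most $2^S$ nodes, and \emph{time} $T$ if every path has at most $T$ tests. We assume that $S\ge\log n$ and $1\le T\le 2^S$. A \emph{randomized} program is a distribution over such programs that is correct with probability at least $2/3$ on each input. Randomness, and all computation between tests, is free.

\paragraph{Linear degeneracy.}
A \emph{$k$-family} $\cF$ is a nonempty set of pairwise non-proportional, nonzero, homogeneous linear forms in $n$ variables. Each form has integer coefficients whose absolute values sum to at most $k$. The problem is to decide whether $f(x)=0$ for some $f\in\cF$.

\paragraph{The random input.}
From now on $x$ has independent \emph{Laplace} coordinates, with density $\frac12e^{-|u|}$. We let $B$ be the least power of two with $B\ge c\,\Gamma S$. The constant $c$ depends only on $r$ and is sufficiently large. In particular, $B\ge64r\Gamma$.

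\paragraph{Windows and tight tests.}
In Sections~\ref{sec:noise} and~\ref{sec:tight}, we fix a deterministic program, and all tests are homogeneous. A test $\tau$ is \emph{$\delta$-tight} if $|\tau(x)|\le\delta$. A \emph{window} $w$ consists of a start node and a length $t$. It \emph{executes} the first $t$ tests on the path that $x$ takes from this node, or fewer if it reaches a sink. The start node need not lie on the path that $x$ takes from the source.

Let $D_\delta(w)$ be the set of variables of the $\delta$-tight tests that $w$ executes. If we cut $w$ into pieces, then each piece is a window whose start node depends on $x$, and $D_\delta(w)$ is the union of the sets $D_\delta$ of the pieces.

\section{Following a program with noisy data}\label{sec:noise}

A test that is far from tight can be answered from an approximation of $x$. We use this to keep most coordinates random while we follow a program.

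Fix a \emph{precision} $\rho\in(0,1]$ and a set $R$ of variables, called the \emph{root}. Put $\nu=\rho/B^2$ and $y=x+\nu\xi$, where $\xi$ is an independent vector of Laplace coordinates. The noise is \emph{small} if $|\xi_i|\le B$ for all $i$. This fails with probability at most $ne^{-B}$. If the noise is small, then every test satisfies
\[
|\tau(x)-\tau(y)|\le r\Gamma B\nu\le\rho .
\]

\paragraph{The observer.}
An \emph{observer} knows $y$, and learns $x_i$ by \emph{opening} the variable $i$. It opens one variable at a time, starting with the root. It then follows one or more windows, and handles each test $\tau$ in three stages:
\begin{enumerate}
\item For every $\sigma\ge\max\{2\rho,|\tau(y)|\}$, it gives a \emph{$\sigma$-mark} to the variables of $\tau$.
\item It may make nominations, as described below.
\item If $|\tau(y)|\le2\rho$, it opens the variables of $\tau$ and follows the sign of $\tau(x)$. Otherwise it follows the sign of $\tau(y)$.
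\end{enumerate}
At the end it opens all remaining variables. Two properties are immediate.
\begin{itemize}
\item[(O1)] A variable outside $R$ is still unopened in stage~2 of the test that gives it its first $\sigma$-mark.
\item[(O2)] If the noise is small, the observer follows the true path of each window $w$. The variables opened by the tests of $w$ include $D_\rho(w)$ and lie in $D_{3\rho}(w)$. The variables that these tests give a $\sigma$-mark include $D_{\sigma-\rho}(w)$ and lie in $D_{\sigma+\rho}(w)$.
\end{itemize}

In stage~2, or between two windows, the observer may \emph{nominate} pairs $(\tau,a)$. Here $\tau$ is any test, executed or not, and $a$ is one of its variables. The choice may depend on $y$ and on the opened values. Each pair is nominated at most once, and only while $\tau$ has an unopened variable. Let $N_\eta$ be the number of nominated pairs whose test is $\eta$-tight. The \emph{load} is the maximum, over variables $i\notin R$, of the number of nominated pairs with $i\in\supp\tau$.

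\begin{lemma}\label{lem:observer}
Every observer satisfies the following.
\begin{enumerate}
\item[(a)] Let $0<\eta\le\eta'\le\nu/B$ and $L\ge1$. The probability that the load is at most $L$ and
\[
N_\eta>e^{6/B}\,\frac{\eta}{\eta'}\,N_{\eta'}+3B^2L
\]
is at most $2e^{-B}$.
\item[(b)] Let $\eta,N>0$. The probability that at most $N$ pairs are nominated and $N_\eta\ge1$ is at most $2\eta N/\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $y$, the coordinates of $x$ are independent, and the density of $x_i$ at $u$ is proportional to $\exp(-|u|-|u-y_i|/\nu)$. This is also the density of an unopened variable given everything the observer knows. Its logarithm is $(2/\nu)$-Lipschitz, because $\nu\le1$. It follows that the density is at most $1/\nu$.

Assign each nominated pair to the variable of its test that is opened last. This variable is outside $R$, and it is opened after the nomination. So just before $i$ is opened, the observer knows the pairs assigned to $i$ and the values of all their other variables. Such a pair is $\eta$-tight exactly when $x_i$ lies in a known interval of length $2\eta/|q_i|\le2\eta$. This has conditional probability at most $2\eta/\nu$. A union bound over the first $\lfloor N\rfloor$ nominated pairs proves (b).

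For (a), put $\gamma=1/B$. At the $m$-th opening, let $X_m$ and $Y_m$ count the assigned pairs that are $\eta$-tight and $\eta'$-tight. If more than $L$ pairs are assigned, we set $X_m=Y_m=0$ instead. This changes nothing when the load is at most $L$. Let $\bar X_m$ and $\bar Y_m$ be the conditional expectations just before the opening.

The two intervals of a pair are concentric, and the larger has length at most $2\nu/B$. The density varies on it by a factor of at most $e^{4\gamma}$. Hence
\[
\bar X_m\le e^{4\gamma}(\eta/\eta')\,\bar Y_m .
\]
Put $\lambda=\gamma/L$. For $0\le u\le L$, convexity gives $e^{\lambda u}\le1+\lambda e^{\gamma}u$ and $e^{-\lambda u}\le1-\lambda e^{-\gamma}u$. So the processes
\[
\exp\Big(\lambda\sum_{m\le M}(X_m-e^\gamma\bar X_m)\Big)
\quad\text{and}\quad
\exp\Big(\lambda\sum_{m\le M}(e^{-\gamma}\bar Y_m-Y_m)\Big)
\]
are supermartingales in $M$. By Markov's inequality, both complete sums are at most $B/\lambda=B^2L$, except with probability $2e^{-B}$. In that case
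\[
\sum_m X_m\le e^{6\gamma}\frac{\eta}{\eta'}\Big(\sum_m Y_m+B^2L\Big)+B^2L .
\]
Since $e^{6\gamma}\le2$, this proves (a).
\end{proof}

\section{Lower bounds for finding a tight test}\label{sec:tight}

A fixed test is $\eps$-tight with probability at most $\eps$. We show that choosing tests adaptively improves this rate only by a polynomial in $\Gamma S$.

\begin{theorem}\label{thm:tight}
Consider a deterministic $(r,\Gamma)$-program with homogeneous tests, time $T$ and space $S$. For every $\eps>0$, the probability that it executes an $\eps$-tight test on $x$ is at most
\[
\eps\,T\cdot B^{(5r+8)2^r}+1/n .
\]
\end{theorem}

We use the following parameters, all powers of two:
\[
K=B^4,\qquad G=B^{5r+8},\qquad
\theta_s=G^{2^s-2^r},\qquad W_s=G^{2^s}/8,\qquad \Delta_s=B^{5r-4-4s}.
\]
They satisfy $\theta_r=1$, $\theta_{s+1}=8W_s\theta_s$, $W_s\ge4K$, $\Delta_{r-1}=B^r$ and $\Delta_s=B^4\Delta_{s+1}$. The index $s$ is the size of the root. At scale $\eps$ we study windows of length $\theta_s/\eps$, so a larger root comes with much longer windows.

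\begin{definition}\label{def:ties}
Let $R$ be a root of size $s<r$. The \emph{free} variables of a test are those outside $R$. For a window $w$, let $Z(R,\eps,w)$ be the set of pairs $(\tau,a)$ such that:
\begin{itemize}
\item $\tau$ is an $\eps$-tight test with $R\subseteq\supp\tau$, not necessarily executed;
\item $a$ is a free variable of $\tau$ that lies in $D_{K\eps}(w)$; and
\item all free variables of $\tau$ lie in $D_{W_s\eps}(w)$.
\end{itemize}
We call $a$ the \emph{anchor} of the pair.
\end{definition}

Every variable of an executed $\eps$-tight test is the anchor of a pair with that test. Therefore
\begin{equation}\label{eq:DZ}
|D_\eps(w)|\le|Z(\emptyset,\eps,w)| .
\end{equation}

We prove the theorem via two claims. The first says that doubling a window at most doubles $|Z|$. The second says that halving $\eps$ halves $|Z|$. Both hold up to small errors.

\subsection{Doubling the window and halving the scale}

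In this subsection we fix a root $R$ of size $s<r$, a power of two $\eps\le\theta_s$, and a window $w$ of length $2\theta_s/\eps$. We write $W=W_s$ and $\Delta=\Delta_s$. Note that $W\eps\le1$.

We call $w$ \emph{sparse} on the input $x$ if, for every variable $i\notin R$, at most $\Delta$ tests $\tau$ satisfy
\begin{equation}\label{eq:sparse}
R\cup\{i\}\subseteq\supp\tau,\qquad
|\tau(x)|\le4W\eps,\qquad
\supp\tau\setminus(R\cup\{i\})\subseteq D_{4W\eps}(w).
\end{equation}
Sparsity will come from the induction hypothesis for the larger root $R\cup\{i\}$.

Let $h$ be a window of length $\theta_s/\eps$. A pair in $Z(R,\eps,w)$ \emph{crosses} $h$ if its anchor lies in $D_{K\eps}(h)$, but the pair is not in $Z(R,\eps,h)$.

\begin{claim}\label{clm:cross}
Fix $h$. Except with probability $(n+2)e^{-B}$, the following holds. If $h$ is one of the two halves of $w$, if $w$ is sparse, and if $|D_{K\eps}(h)|\le8W/B^4$, then at most $4rB^2\Delta$ pairs cross $h$.
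\end{claim}

\begin{proof}
We use an observer with root $R$ and precision $\rho=W\eps/4$. It first follows $h$, and then follows $w$ from its start node. After $h$, it collects in a set $D$ the variables of those tests of $h$ that it opened and found to be $K\eps$-tight. From then on, it nominates a pair $(\tau,a)$ as soon as all of the following hold:
\begin{itemize}
\item $a\in D\setminus R$ and $R\cup\{a\}\subseteq\supp\tau$;
\item $|\tau(y)|\le2\rho$;
\item every free variable of $\tau$ has a $2W\eps$-mark; and
\item $\tau$ has an unopened variable.
\end{itemize}
Suppose that the noise is small and that the three hypotheses hold. Since $K\eps\le\rho$, we have $D=D_{K\eps}(h)$ by (O2).

We first show that every crossing pair $(\tau,a)$ is nominated. It meets the first two conditions, because $\tau$ is $\eps$-tight. Its free variables lie in $D_{W\eps}(w)$, so they are all marked eventually. One of them is not in $D_{W\eps}(h)$. As $3\rho\le W\eps$, this variable is unopened at the end of $h$. If all free variables are marked by then, the pair is nominated at that moment. Otherwise it is nominated when the last one is marked, by (O1). Hence at most $N_\eps$ pairs cross $h$.

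Next we count the nominations. As $h$ is a half of $w$, all variables with a $2W\eps$-mark lie in $D_{4W\eps}(w)$. Every nominated test is $3\rho$-tight. So it satisfies \eqref{eq:sparse} for each of its free variables $i$. By sparsity, the load is at most $r\Delta$, and each anchor occurs in at most $\Delta$ nominated pairs. In total, at most $8W\Delta/B^4$ pairs are nominated.

Apply Lemma~\ref{lem:observer}(a) with $\eta=\eps$, $\eta'=\nu/B=W\eps/(4B^3)$ and $L=r\Delta$. Outside its exceptional event,
\[
N_\eps\le2\cdot\frac{4B^3}{W}\cdot\frac{8W\Delta}{B^4}+3rB^2\Delta\le4rB^2\Delta .
\]
The statement of the claim involves only $x$. It can fail only if the noise is not small or the exceptional event occurs.
\end{proof}

\begin{claim}\label{clm:halve}
Except with probability $(n+2)e^{-B}$, the following holds. If $w$ is sparse, then
\[
|Z(R,\eps/2,w)|\le\tfrac12e^{6/B}\,|Z(R,\eps,w)|+3rB^2\Delta .
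\]
\end{claim}

\begin{proof}
We use an observer with root $R$ and precision $\rho=B^3\eps\le K\eps/4$, which follows $w$. Consider the pairs $(\tau,a)$ with $a\notin R$, $R\cup\{a\}\subseteq\supp\tau$ and $|\tau(y)|\le2\rho$. The observer nominates such a pair as soon as $a$ has a $\frac34K\eps$-mark and all free variables have a $\frac34W\eps$-mark. By (O1), the variable that receives the last of these marks is unopened, so the nomination is allowed.

Suppose that the noise is small and that $w$ is sparse. By (O2), the variables with a $\frac34K\eps$-mark include $D_{K\eps/2}(w)$ and lie in $D_{K\eps}(w)$. The same holds with $W$ in place of $K$. So every pair in $Z(R,\eps/2,w)$ is nominated, and every nominated $\eps$-tight pair lies in $Z(R,\eps,w)$. That is,
\[
|Z(R,\eps/2,w)|\le N_{\eps/2}\qquad\text{and}\qquad N_\eps\le|Z(R,\eps,w)| .
\]
Every nominated test satisfies \eqref{eq:sparse} for each of its free variables, so the load is at most $r\Delta$. Since $\nu/B=\eps$, we may apply Lemma~\ref{lem:observer}(a) with $\eta=\eps/2$ and $\eta'=\eps$.
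\end{proof}

\subsection{The induction over scales}

\begin{lemma}\label{lem:induction}
With probability at least $1-1/(2n)$, the following holds for all integers $0\le j\le B/10-1$ and all roots $R$ of size $s<r$ with $2^{-j}\le\theta_s$. Every window $w$ of length $\theta_s2^j$ satisfies
\[
|Z(R,2^{-j},w)|\le A_s(j):=(j+1)\,e^{6j/B}B^3\Delta_s\le B^4\Delta_s/5 .
\]
\end{lemma}

\begin{proof}
There are at most $B\cdot n^r\cdot4^S$ choices for $j$, the root, and two start nodes. So Claims~\ref{clm:cross} and~\ref{clm:halve} hold for all choices, except with probability $2Bn^r4^S(n+2)e^{-B}$. This is at most $1/(2n)$, because $B\ge cS\ge c\log n$. Fix an input $x$ for which they all hold. The rest of the proof is deterministic. We use induction on $j$, for all roots simultaneously.

If $2^{-j}=\theta_s$, then $w$ has length one. The root and the executed test together have at most $2r$ variables. Hence $|Z|\le r(4r\Gamma+1)^r\le B^{r+1}\le A_s(j)$.

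Now let $\eps=2^{-j}\le\theta_s$, and assume the bound at all scales that are at least $\eps$. We prove it at scale $\eps/2$, for a root $R$ of size $s$ and a window $w$ of length $2\theta_s/\eps$. We first verify the hypotheses of the two claims.

\emph{The window $w$ is sparse.} Fix $i\notin R$. At most $(2\Gamma)^r\le B^r$ tests have support exactly $R\cup\{i\}$. If $s=r-1$, no other test satisfies \eqref{eq:sparse}, and we are done. If $s<r-1$, each other test that satisfies \eqref{eq:sparse} occurs in a pair of $Z(R\cup\{i\},4W_s\eps,w)$. The length of $w$ equals $\theta_{s+1}/(4W_s\eps)$, so the induction hypothesis applies to this set. The total is at most $B^r+B^4\Delta_{s+1}/5\le\Delta_s$.

\emph{Each half $h$ of $w$ has $|D_{K\eps}(h)|\le8W_s/B^4$.} Put $M=K\theta_s/\theta_0=B^4G^{2^s-1}$. If $K\eps\le\theta_0$, cut $h$ into $M$ pieces of length $\theta_0/(K\eps)$. By \eqref{eq:DZ} and the induction hypothesis for the empty root, each piece contributes at most $B^4\Delta_0=B^{5r}$ variables. If $K\eps>\theta_0$, then $h$ has length less than $M$, and each test contributes at most $r$ variables. In both cases
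\[
|D_{K\eps}(h)|\le MB^{5r}=G^{2^s}/B^4=8W_s/B^4 .
\]

The anchor of a pair in $Z(R,\eps,w)$ lies in $D_{K\eps}(h)$ for some half $h$. The pair then lies in $Z(R,\eps,h)$ or crosses $h$. By the induction hypothesis and Claim~\ref{clm:cross},
\[
|Z(R,\eps,w)|\le2A_s(j)+8rB^2\Delta_s .
\]
Claim~\ref{clm:halve} now gives
\[
|Z(R,\eps/2,w)|\le e^{6/B}A_s(j)+11rB^2\Delta_s\le e^{6/B}A_s(j)+B^3\Delta_s\le A_s(j+1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tight}]
Let $\delta=2^{-j}$ be the largest power of two that is at most $\theta_0/T$. Then $j\le1+S+2^r\log G$, which is at most $B/10-1$ for large $c$. The window $w$ of length $\theta_0/\delta$ that starts at the source covers the whole computation. By Lemma~\ref{lem:induction}, we have $|Z(\emptyset,\delta,w)|\le B^{5r}$, except with probability $1/(2n)$.

If $\eps>\delta/4$, then the claimed bound $\eps TG^{2^r}+1/n$ exceeds one. So assume $\eps\le\delta/4$. We use an observer with empty root and precision $\rho=\delta/4$, which follows $w$. It nominates each pair $(\tau,a)$ with $|\tau(y)|\le2\rho$ as soon as all variables of $\tau$ have a $2\rho$-mark. This is allowed by (O1).

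If the noise is small, all nominated pairs lie in $Z(\emptyset,\delta,w)$, and every executed $\eps$-tight test occurs in a nominated pair. We have $\nu=\delta/(4B^2)$ and $1/\delta<2TG^{2^r-1}$. By Lemma~\ref{lem:observer}(b), the probability of executing an $\eps$-tight test is at most
\[
\frac{2\eps B^{5r}}{\nu}+ne^{-B}+\frac1{2n}
\le16\,\eps TB^{5r+2}G^{2^r-1}+\frac1n
\le\eps TG^{2^r}+\frac1n .\qedhere
\]
\end{proof}

\section{Lower bounds for linear degeneracy}\label{sec:degeneracy}

We now turn a nearly degenerate input into a degenerate one, as in the adversary arguments of~\cite{Erickson,AC}. A program can notice the change only by executing a tight test. For a deterministic program $P$, let $P^\circ$ be the program obtained by deleting the constant term of every test. For the rest of the paper, put
\[
C=(5r+8)2^r+1 .
\]

\begin{lemma}\label{lem:stable}
Let $\eps,U>0$ with $\eps U\ge2\Gamma$. Suppose that $P^\circ$ executes no $\eps$-tight test on $x$. If $\|z-Ux\|_\infty\le\eps U/(2r\Gamma)$, then $P$ follows the same path on $z$ as $P^\circ$ does on $x$.
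\end{lemma}

\begin{proof}
Let $q_0+\tau$ be a test on this path, with $\tau$ homogeneous. Then
\[
|q_0+\tau(z)-U\tau(x)|\le\Gamma+\eps U/2\le\eps U<U|\tau(x)| .
\]
So $q_0+\tau(z)$ and $\tau(x)$ have the same sign.
\end{proof}

\begin{theorem}\label{thm:main}
Let $\cF$ be any $k$-family. Every randomized $(r,\Gamma)$-program with space $S$ that decides whether some form in $\cF$ vanishes has time
\[
T=\Omega\big(|\cF|/(\Gamma S)^C\big).
\]
This holds even if the program only has to be correct on integers of absolute value at most $n^{k+2}$.
\end{theorem}

\begin{proof}
Put $F=|\cF|\le(2n+1)^k$ and $\eta=1/F$. We first show that, with constant probability, some $f\in\cF$ has $|f(x)|\le\eta$. Let $X$ be the number of such forms.

Fix $f\in\cF$ and one of its variables. Conditioning on the other variables gives $\Pr[|f(x)|\le\eta]\le\eta$. With probability at least $2^{-k}$, the other variables of $f$ all lie in $[-1,1]$. The chosen variable then has to fall in an interval of length at least $2\eta/k$ inside $[-k,k]$. Hence $\Pr[|f(x)|\le\eta]\ge c_k\eta$, where $c_k=(2e)^{-k}/k$.

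Two distinct forms $f,g\in\cF$ have a nonzero integer $2\times2$ minor. Given all variables outside this minor, $(f(x),g(x))$ has density at most $1/4$. So both values lie in $[-\eta,\eta]$ with probability at most $\eta^2$. We conclude that $\E X\ge c_k$ and $\E X^2\le2$, and thus $\Pr[X\ge1]\ge c_k^2/2$.

Let $U=k\cdot k!\cdot nF$. Obtain $z$ from $Ux$ by rounding each coordinate to a nearest multiple of $k!$. If $f(z)=0$, then $|f(x)|\le1/(nF)$. So no form vanishes on $z$, except with probability $1/n$. Also $\|x\|_\infty\le2\ln n$, except with probability $1/n$. Call $x$ \emph{good} if both statements hold and $X\ge1$. Then $x$ is good with probability at least $c_k^2/3$.

Let $x$ be good, and choose $f\in\cF$ with $|f(x)|\le\eta$. Then $f(z)$ is a multiple of $k!$, and $|f(z)|\le2U/F$. Choose a nonzero coefficient $f_i$ of $f$, and obtain $z'$ from $z$ by subtracting the integer $f(z)/f_i$ from coordinate $i$. Now $f(z')=0$. Both $z$ and $z'$ are within distance $3U/F$ of $Ux$ in every coordinate, and their entries have absolute value at most $n^{k+2}$.

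A program $P$ drawn from the randomized program is correct on both $z$ and $z'$ with probability at least $1/3$. It then follows different paths on them. By Lemma~\ref{lem:stable} with $\eps=6r\Gamma/F$, the program $P^\circ$ executes an $\eps$-tight test on $x$. Over the choice of $x$ and $P$, this happens with probability at least $c_k^2/9$. Applying Theorem~\ref{thm:tight} to each $P^\circ$ gives
\[
\frac{c_k^2}{9}\le\frac{6r\Gamma}{F}\cdot T\cdot B^{C-1}+\frac1n .
\]
The theorem follows, since $B=O(\Gamma S)$.
\end{proof}

Brute force is a $(k,k)$-program with time $|\cF|$ and space $O(\log n)$. So for every $k$-family, it is within a polylogarithmic factor of every program with constant $r$ and polylogarithmic $S$ and $\Gamma$. We list some special cases.

\begin{corollary}
For randomized $(r,\Gamma)$-programs, $T\cdot(\Gamma S)^C$ is:
\begin{itemize}
\item $\Omega(n^2)$ for element distinctness and for set intersection;
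\item $\Omega(n^k)$ for $k$-SUM;
\item $\Omega(n^4)$ for deciding whether all $n^2$ sums in $X+Y$ are distinct; and
\item $\Omega(t)$ for detecting a triangle of weight zero in any fixed graph with $t$ triangles, where the input is the list of edge weights.
\end{itemize}
\end{corollary}

\paragraph{The dependence on $S$ and $\Gamma$.}
The exponent of $S$ must grow with $r$. Split the input into blocks of size $b$, and run the tree of~\cite{KLM} on every union of $k$ blocks. This is a $(2k,1)$-program for $k$-SUM with time $O((n/b)^k\,b\log^2b)$ and space $O(b\log^2b+\log n)$. Hence $T=\widetilde O(n^k/S^{k-1})$ is achievable for $S\le n$.

Some bound on $\Gamma$ is needed as well. If the entries are integers of absolute value at most $\Gamma=n^{O(1)}$, a program can read each of them by binary search. It can then run the algorithm of~\cite{BCM}, which solves element distinctness in time $\widetilde O(n^{3/2})$ and space $O(\log n)$.

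\section{Element distinctness with many duplicates}

Following~\cite{HRR}, we now fix the duplicates of the input and ask how fast one can be found. Let $G_m$ be the graph on $n$ vertices that consists of $m$ disjoint edges and isolated vertices. A list has \emph{type} $G_m$ if the graph that joins its equal entries is isomorphic to $G_m$. Comparing $O(n^2/m)$ random pairs finds a duplicate in such a list with probability at least $2/3$, in space $O(\log n)$. This is nearly optimal, even for programs that know $m$ and use longer tests.

\begin{theorem}\label{thm:dup}
Let $r\ge2$ and $1\le m\le n/10^6$. Every randomized $(r,\Gamma)$-program with space $S$ that outputs a pair of equal entries on lists of type $G_m$ has time $T=\Omega\big(n^2/(m(\Gamma S)^C)\big)$.
\end{theorem}

\begin{proof}
Put $\eta=100m/n^2$, and call a pair $\{i,j\}$ \emph{close} if $|x_i-x_j|\le\eta$. The difference $x_i-x_j$ has density $(1+|u|)e^{-|u|}/4$, so a pair is close with probability at least $\eta/4$. Two distinct pairs that share an index are both close with probability at most $\eta^2$.

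Let $X$ count the close pairs, and let $Y$ count the couples of distinct close pairs that share an index. We have $n^3\eta^2\le m/100$. Hence $\E X\ge10m$, $\operatorname{Var}X\le\E X+m/100$ and $\E Y\le m/100$. By the inequalities of Chebyshev and Markov, $X-Y\ge m$ with probability at least $1/2$. In that case there are $m$ disjoint close pairs.

Let $U=n^4$, and round $Ux$ to a nearest integer vector $z$. Its entries are distinct, except with probability $1/n^2$. If both events occur, obtain $z'$ by copying one entry of each of the $m$ pairs onto the other. Then $z'$ has type $G_m$ and $\|z'-Ux\|_\infty\le2\eta U$.

Extend each program $P$ by a final test that compares the two entries it outputs. This adds one to the time and to the space. Put $\eps=4r\Gamma\eta$. If $P^\circ$ executes no $\eps$-tight test on $x$, then by Lemma~\ref{lem:stable} the pair that $P$ outputs on $z'$ is not close, and $P$ errs. So $P^\circ$ executes an $\eps$-tight test with probability at least $\frac23(\frac12-\frac1{n^2})$. Theorem~\ref{thm:tight} completes the proof.
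\end{proof}

\section{Affine degeneracy}

Finally, we consider $n$ points in $\mathbb R^d$, for a constant $d\ge2$, and ask whether $d+1$ of them lie on a hyperplane. An \emph{orientation program} is a branching program whose nodes ask for the orientation of $d+1$ input points, or compare the same coordinate of two input points. Erickson and Seidel~\cite[DCG'95]{ES} showed that $\Omega(n^d)$ orientation tests are needed with unlimited space. Brute force uses $O(n^{d+1})$ tests and space $O(\log n)$.

\begin{theorem}\label{thm:affine}
Every randomized orientation program with space $S$ that detects affine degeneracy in $\mathbb R^d$ has time $T=\Omega(n^{d+1}/S^C)$, where $C$ is the exponent for $r=d+1$.
\end{theorem}

\begin{proof}
We place the points on the curve $\omega(u)=(u,u^2,\dots,u^{d-1},u^{d+1})$, as in Erickson~\cite[SICOMP'99]{Erickson99}. The orientation determinant of $\omega(u_0),\dots,\omega(u_d)$ is
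\[
(u_0+\dots+u_d)\prod_{i<j}(u_j-u_i).
\]
The order of two coordinates $u_i^\ell$ and $u_j^\ell$ is determined by the signs of $u_i-u_j$ and $u_i+u_j$. So on the points $\omega(z_1),\dots,\omega(z_n)$, each node can be replaced by a $(d+1,1)$-program of constant size with input $z$. The time grows by a constant factor and the space by an additive constant.

These points are degenerate exactly when two entries of $z$ are equal or $d+1$ entries sum to zero. The corresponding forms are a $(d+1)$-family of size $\Theta(n^{d+1})$, and Theorem~\ref{thm:main} applies.
\end{proof}

\end{document}
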